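\documentclass[12pt]{article}
\usepackage{latexsym,amsmath,amssymb}

\newtheorem{dfn}{Definition}[section]
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{lmma}[dfn]{Lemma}
\newtheorem{ppsn}[dfn]{Proposition}
\newtheorem{crlre}[dfn]{Corollary}
\newtheorem{rmrk}[dfn]{Remark}

\newcommand{\cla}{{\cal A}}
\newcommand{\clb}{{\cal B}}
\newcommand{\clf}{{\cal F}}
\newcommand{\clh}{{\cal H}}
\newcommand{\cll}{{\cal L}}
\newcommand{\clq}{{\cal Q}}
\newcommand{\GG}{{\mathbb G}}
\newcommand{\ot}{\otimes}
\newcommand{\raro}{\rightarrow}
\newcommand{\lgl}{\langle}
\newcommand{\rgl}{\rangle}
\newcommand{\Dom}{{\rm Dom}}
\newcommand{\re}{{\rm Re}\,}
\newcommand{\id}{{\rm id}}
\newcommand{\prf}{\noindent{\it Proof :-}\\}
\newcommand{\qed}{\mbox{}\hfill $\Box$\vspace{1ex}}

\begin{document}
\begin{center}
{\Large {\bf Standard Form of Completely Positive Semigroups\\[1mm]
on the Compact Operators}}
\end{center}
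\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
The theorem of Lindblad and of Gorini, Kossakowski and Sudarshan is extended to
all strongly continuous semigroups of completely positive contractions on the
$C^*$ algebra of compact operators, with no hypothesis on the domain of the
generator. Each of them is the minimal solution of a master equation in standard
form. The semigroups which do not increase the trace, among them all semigroups
of unital channels, are characterized by two inequalities on the coefficients. As
an application, every weakly continuous convolution semigroup of states on a
regular locally compact quantum group is realized by a L\'evy process on Fock
space.
\end{abstract}
{\bf AMS Subject Classification} : 46L57, 47D06, 81S22, 81S25

\section{Introduction}
A norm-continuous semigroup of normal completely positive (CP) contractions on
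$\clb(h)$ has a generator of the form $x\mapsto K^*x+xK+\sum_iR_i^*xR_i$
(\cite{Lin}, \cite{GKS}). For unbounded $K$ and $R_i$, Davies \cite{Dav1}
attached a minimal semigroup to this expression, and the semigroups so obtained
are called standard. Which semigroups are standard is an old problem, surveyed in
\cite{SHW}. On $\clb(h)$ not all of them are (\cite{Hol}, \cite{SHW}). We settle
the $C^*$ algebraic form of the problem: {\it every} strongly continuous
semigroup of CP contractions on the compact operators is standard, and its
generator is the maximal realization of the above expression (Theorem
\ref{main}). This covers all the semigroups on $\clb(h)$ which do not increase
the trace, and for these we find the exact condition on $K$ and $R_i$ (Theorem
\ref{trace}). We then deduce that Sch\"urmann's realization of quantum L\'evy
processes on Fock space holds for all weakly continuous convolution semigroups
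on regular locally compact quantum groups (Theorem \ref{levy}).

Our approach has points in common with the work of Goswami and Sinha \cite{GS} on stochastic
dilation. They control an unbounded generator by means of a trace, which moves
the semigroup to a smaller space where it is strongly continuous and has an
adjoint of the same kind, and by means of a group action, which supplies regular
elements by averaging. The coefficient $R$ then comes from a positive definite
kernel, and the semigroup is identified with that of Davies through its
resolvent. The trace plays a similar role in Sections 3 and 5, and averaging in
Section 6. In our situation either one of them carries the semigroup into the
compact operators. However, in \cite{GS} the smooth elements are assumed to lie
in the domain, and symmetry dictates $K=-\frac12R^*R$. Without such assumptions
there is no candidate for $K$, and the main new step is to produce one by a fixed
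point argument (Section 4).

The closest earlier work is that of Davies \cite{Dav2}, who obtained a standard
form on the compact operators under an additional hypothesis involving a
distinguished pure state. The forms found in \cite{AB} and \cite{AZ} also need
additional hypotheses, or hold on subspaces not known to be dense. For symmetric
semigroups the Dirichlet form is described by a derivation in \cite{CiS} and
\cite{VW}. The commutative model of our theorem is the minimality of Feller
chains on a countable set (see \cite{RR}). Fock space realizations of L\'evy
processes were known for $\ast$-bialgebras, hence for compact quantum groups
(\cite{Sch}), and for norm-continuous convolution semigroups (\cite{LS2}). The
weakly continuous ones are studied in \cite{LS1} and \cite{SV}, and a related
classical result is Tsirelson's linearization of unitary Brownian motions
\cite{Ts}.

\section{Preliminaries}
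All Hilbert spaces are separable, and inner products are linear in the second
variable. A vector $\zeta$ is also regarded as a map from $\mathbb C$, so that
$\zeta^*=\lgl\zeta,\cdot\rgl$ and $\xi\zeta^*$ is an operator of rank one. We fix
a Hilbert space $h\neq 0$, and denote by $\cla$ the compact operators on $h$ and
by $\tau$ the usual trace. A quantum dynamical semigroup (q.d.s.) is an
ultraweakly continuous semigroup $(T_t)_{t\geq0}$ of normal CP contractions on
$\clb(h)$ with $T_0=\id$. Its resolvent is
$G_\lambda=\int_0^\infty e^{-\lambda t}T_t\,dt$, $\lambda>0$.

\begin{dfn}
A pair $(K,R)$ is {\bf admissible} if $K$ generates a strongly continuous
contraction semigroup $C_t$ on $h$, and $R:\Dom(K)\raro h\ot k_0$ is a linear
map, for some Hilbert space $k_0$, with
\begin{equation}\label{adm}
\|R\xi\|^2\leq-2\re\lgl\xi,K\xi\rgl,\qquad \xi\in\Dom(K).
\end{equation}
\end{dfn}
For an orthonormal basis $(f_i)$ of $k_0$ we put $R_i=(1\ot f_i^*)R$. The form
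generator of the pair is given, for $x\in\clb(h)$ and $\xi,\xi'\in\Dom(K)$, by
$$\clf(x)[\xi',\xi]=\lgl K\xi',x\xi\rgl+\lgl\xi',xK\xi\rgl
+\lgl R\xi',(x\ot1)R\xi\rgl.$$
We shall use the following known result (\cite{Dav1}; see \cite[Chapter 3]{Fag}
for this formulation).

\begin{ppsn}\label{minimal}
For an admissible pair, put $T^{(0)}_t(x)=C_t^*xC_t$ and
$$\lgl\xi',T_t^{(n+1)}(x)\xi\rgl=\int_0^t
\lgl RC_s\xi',(T^{(n)}_{t-s}(x)\ot1)RC_s\xi\rgl\,ds,\qquad\xi,\xi'\in\Dom(K).$$
Then $T^{\min}_t(x)=\sum_{n\geq0}T_t^{(n)}(x)$ converges ultraweakly and defines
a q.d.s., which satisfies
\begin{equation}\label{master}
\lgl\xi',T_t^{\min}(x)\xi\rgl=\lgl\xi',x\xi\rgl
+\int_0^t\clf(T_s^{\min}(x))[\xi',\xi]\,ds.
\end{equation}
\end{ppsn}
A q.d.s. is {\bf standard} if it is the minimal semigroup $T^{\min}$ of some
admissible pair. This is the definition of \cite{SHW}. For fixed $\lambda>0$,
define normal CP maps $P$ and $Q$ by
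$$P(x)=\int_0^\infty e^{-\lambda t}C_t^*xC_t\,dt,\qquad
\lgl\xi',Q(x)\xi\rgl=\int_0^\infty e^{-\lambda t}
\lgl RC_t\xi',(x\ot1)RC_t\xi\rgl\,dt.$$
By (\ref{adm}) and an integration by parts, $Q(1)\leq1-\lambda P(1)$. Taking
Laplace transforms in Proposition \ref{minimal}, we see that the resolvent of
$T^{\min}$ is $G^{\min}_\lambda=\sum_{n\geq0}Q^nP$.

\begin{lmma}\label{unique}
Let $x\in\clb(h)$, and let $y$ be a compact operator such that
$\lambda y-\clf(y)=x$ as forms on $\Dom(K)$. Then $y=G^{\min}_\lambda(x)$.
\end{lmma}
\prf
Integrating the derivative of $e^{-\lambda t}\lgl C_t\xi',yC_t\xi\rgl$ over
$[0,\infty)$, we get $y=P(x)+Q(y)$. Hence $y=\sum_{n<N}Q^nP(x)+Q^N(y)$, and it is
enough to show that $Q^N(z)\raro0$ weakly for each positive compact $z$. Fix
$\varepsilon>0$. As $P(1)$ is injective, $(\varepsilon+cP(1))^{-1/2}$ tends
strongly and boundedly to $0$ when $c\raro\infty$. Its product with $z^{1/2}$
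therefore tends to $0$ in norm, so that $z\leq\varepsilon+cP(1)$ for some $c$.
Thus $0\leq Q^N(z)\leq\varepsilon+cQ^NP(1)$. The last term tends weakly to $0$,
because $\sum_NQ^NP(1)$ converges.
\qed

For a normal CP contraction $T$ and $B\in\clb(h)$, let us write $B\prec T$ when
the map $x\mapsto T(x)-B^*xB$ is CP. Such a $B$ is a contraction.

\begin{lmma}\label{dom}
(i) If $T(x)=V^*(x\ot1)V$ with $V:h\raro h\ot k$, then $(1\ot f^*)V\prec T$ for
each $f$ in the unit ball of $k$.\\
(ii) If $B\prec T$ and $B'\prec T'$, then $B'B\prec T\circ T'$.\\
(iii) Suppose that $T(\cla)\subseteq\cla$, that $\|T_n(x)-T(x)\|\raro0$ for
$x\in\cla$, and that $B_n\prec T_n$ converge weakly to $B$. Then
$B_n^*\raro B^*$ strongly and $B\prec T$.
\end{lmma}
\prf
In (i) the difference is $V^*(x\ot(1-ff^*))V$, and (ii) holds because CP maps
compose. For (iii), let $\zeta_n=B_n^*\zeta$, so that
$\zeta_n\zeta_n^*\leq T_n(\zeta\zeta^*)$. For every projection $q$ of finite rank,
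$$\limsup_n\|(1-q)\zeta_n\|^2\leq\|(1-q)T(\zeta\zeta^*)(1-q)\|.$$
The right side can be made arbitrarily small, since $T(\zeta\zeta^*)$ is compact.
So the weakly convergent sequence $\zeta_n$ converges in norm. It follows that
$B_n^*xB_n\raro B^*xB$ in norm for compact $x$. Hence $x\mapsto T(x)-B^*xB$ is CP
on $\cla$, and on $\clb(h)$ by normality.
\qed

\section{Assumptions on the semigroup}
Let $T_t$ be a q.d.s. on $\clb(h)$, not necessarily conservative. We consider two
conditions.\\[1mm]
{\bf Assumptions:}\\
({\bf A1}) $T_t(\cla)\subseteq\cla$ for all $t$.\\
({\bf A2}) $\tau(T_t(x))\leq\tau(x)$ for all $t$ and all $x\geq0$.\\[1mm]
The second holds for every semigroup of unital channels. It also holds for every
$\tau$-symmetric q.d.s., as one sees by taking $y=1$ in the defining relation
$\tau(T_t(x)y)=\tau(xT_t(y))$, $x,y\geq0$.

\begin{lmma}\label{feller}
(i) {\bf A2} implies {\bf A1}.\\
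(ii) Restriction to $\cla$ is a bijection from the q.d.s. satisfying {\bf A1}
onto the strongly continuous semigroups of CP contractions on $\cla$.
\end{lmma}
\prf
Under {\bf A2} each $T_t$ preserves the trace class, whose norm closure is $\cla$.
For (ii), the weak topology of the Banach space $\cla$ is its ultraweak topology,
and a weakly continuous semigroup on a Banach space is strongly continuous.
Conversely, let $T_t$ be given on $\cla$, and let $\rho\geq0$ be of trace class.
Then $T_t^*\rho\raro\rho$ in the weak operator topology as $t\raro0$, while
$T_t^*\rho\geq0$ and $\tau(T_t^*\rho)\leq\tau(\rho)$. This forces convergence in
trace norm. So the biduals $T_t^{**}$ form a q.d.s., which is the only normal
extension.
\qed

Until the end of Section 4 we assume {\bf A1}, and $\cll$ denotes the norm
generator on $\cla$. We do not know that $\Dom(\cll)$ contains any nonzero
operator of finite rank. The following substitute will be enough.

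\begin{lmma}\label{peak}
There are a unit vector $\xi_0$, a positive $a\in\cla$ and a constant $M$ such
that, with $p=\xi_0\xi_0^*$,
$$a\xi_0=\xi_0,\qquad a\leq\tfrac12(1+p),\qquad\|T_t(a)-a\|\leq Mt\quad(t\geq0).$$
\end{lmma}
\prf
Take a projection $q$ of rank one, and $\lambda$ so large that
$\|\lambda G_\lambda(q)-q\|<\frac14$. The largest eigenvalue of the positive
compact operator $\lambda G_\lambda(q)$ exceeds $\frac34$, and all the others,
counted with multiplicity, are less than $\frac14$. Divide by the largest
eigenvalue to get $a\in\Dom(\cll)$, let $\xi_0$ be the corresponding eigenvector,
and put $M=\|\cll(a)\|$.
\qed

\section{Construction of the drift}
Our aim here is to find a strongly continuous semigroup $C_t$ on $h$ with
$C_t\prec T_t$. It will be a limit of powers of operators $B\prec T_t$ for small
$t$. Such limits always exist, but they may vanish. The first lemma says that one
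vector suffices to exclude this.

\begin{lmma}\label{limit}
Let $t_n=2^{-n}$, and let $B_n\prec T_{t_n}$ for all large $n$. Along a
subsequence, $(B_n^{r/t_n})^*$ converges strongly to an operator $C_r^*$ for every
dyadic rational $r>0$. If $C_r\eta\raro\eta$ as $r\raro0$ for some $\eta\neq0$,
then $(C_r)$ extends to a strongly continuous contraction semigroup with
$C_t\prec T_t$ for all $t\geq0$.
\end{lmma}
\prf
By Lemma \ref{dom}(ii), $B_n^{r/t_n}\prec T_r$ for large $n$. A diagonal argument
gives a subsequence along which these operators have weak limits $C_r$. By Lemma
\ref{dom}(iii) the adjoints converge strongly and $C_r\prec T_r$. In particular
$C^*_{r+r'}=C_r^*C_{r'}^*$.

Let $\zeta$ be a unit vector with $\lgl\zeta,\eta\rgl\neq0$. We have
$(C_r^*\zeta)(C_r^*\zeta)^*\leq T_r(\zeta\zeta^*)$, and the right side tends to
$\zeta\zeta^*$ in norm. Hence $C_r^*\zeta=c_r\zeta+o(1)$ as $r\raro0$, for some
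scalars $c_r$. On the other hand
$\lgl C_r^*\zeta,\eta\rgl\raro\lgl\zeta,\eta\rgl$, and so $c_r\raro1$. Such vectors
$\zeta$ are total, whence $C_r^*\raro1$ strongly. By the semigroup law each orbit
$r\mapsto C_r^*\zeta$ is uniformly continuous. Thus $(C_r^*)$ extends to a strongly
continuous semigroup, and its adjoint semigroup is strongly continuous too. Lemma
\ref{dom}(iii) gives $C_t\prec T_t$ for all real $t\geq 0$.
\qed

We now choose the operators $B_n$. If $T_t(x)=V^*(x\ot1)V$ and $\eta\in h$, there
is a choice of $f$ for which replacing $V\eta$ by $(1\ot f^*)V\eta$ loses nothing
in the direction of $\xi_0$. The loss in the other directions is controlled by the
element $a$ of Lemma \ref{peak}. This $f$ depends on $\eta$, so that the two have
to be found together.

\begin{lmma}\label{fixed}
Let $\kappa=8M+1$ and $0<t\leq(4\kappa)^{-1}$. There are $B\prec T_t$ and
$\eta\in h$ with
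$$\|\eta\|\leq1,\qquad\lgl\xi_0,\eta\rgl\geq\tfrac14,\qquad
\|B\eta-\eta\|\leq2\kappa t.$$
\end{lmma}
\prf
Put $s=\kappa t$, so that $s\leq\frac14$ and $Mt\leq s/8$. Write
$T_t(x)=V^*(x\ot1)V$ with a contraction $V:h\raro h\ot k$, and let
$E=(\xi_0^*\ot1)V:h\raro k$. Since $E^*E=T_t(p)$, the operator $E$ is compact. For
$\eta$ in the closed unit ball of $h$, define
$$f_\eta=\frac{E\eta}{\max(\|E\eta\|,s/2)},\qquad B_\eta=(1\ot f_\eta^*)V,\qquad
F(\eta)=(1-s)B_\eta\eta+s\xi_0.$$
Then $F$ maps the ball into itself. If $\eta_n\raro\eta$ weakly, then
$f_{\eta_n}\raro f_\eta$ and $B_{\eta_n}\raro B_\eta$ in norm, so that
$F(\eta_n)\raro F(\eta)$ weakly. The ball is convex, and it is compact and
metrizable in the weak topology. By the Schauder-Tychonoff theorem $F$ has a fixed
point $\eta$. Write $f=f_\eta$ and $B=B_\eta$. Then $B\prec T_t$ and
\begin{equation}\label{fp}
\eta=(1-s)B\eta+s\xi_0.
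\end{equation}
Hence $\|B\eta-\eta\|=s\|B\eta-\xi_0\|\leq2s$. Moreover
$\lgl\xi_0,B\eta\rgl=\lgl f,E\eta\rgl\geq0$, which gives $\|\eta\|\geq s$. It
remains to replace this lower bound by one independent of $t$.

Let $b=1-a$, so that $b\geq0$ and $b\xi_0=0$, and put
$$\beta=\|\eta\|^2-\lgl\eta,T_t(a)\eta\rgl,\qquad\gamma=\lgl B\eta,bB\eta\rgl.$$
We have $0\leq\gamma\leq\lgl\eta,T_t(b)\eta\rgl\leq\beta$. By Lemma \ref{peak} and
(\ref{fp}),
\begin{equation}\label{est}
\beta\leq\lgl\eta,b\eta\rgl+Mt\|\eta\|^2\leq(1-s)^2\gamma+\tfrac s8\|\eta\|^2.
\end{equation}
As $(1-s)^2\gamma\leq(1-s)\beta$, it follows that $\beta\leq\frac18\|\eta\|^2$. From
$a\leq\frac12(1+p)$ we also get $\beta\geq\frac12(\|\eta\|^2-\|E\eta\|^2)$. Thus
$\|E\eta\|^2\geq\frac34\|\eta\|^2$, and in particular
\begin{equation}\label{Eeta}
\|E\eta\|\geq\tfrac34\|\eta\|>s/2.
\end{equation}
So $f=E\eta/\|E\eta\|$ is a unit vector, and $\lgl\xi_0,B\eta\rgl=\|E\eta\|$.

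Now decompose $V\eta=B\eta\ot f+w$ with $w\in h\ot f^\perp$. Then
$\|w\|^2\leq\|\eta\|^2-\|B\eta\|^2$, and
$$(\xi_0^*\ot1)w=E\eta-\|E\eta\|f=0.$$
Consequently
$$\lgl\eta,T_t(a)\eta\rgl=\lgl B\eta,aB\eta\rgl+\lgl w,(a\ot1)w\rgl
\leq\|B\eta\|^2-\gamma+\tfrac12\|w\|^2,$$
which yields $\beta\geq\gamma+\frac12(\|\eta\|^2-\|B\eta\|^2)$. Comparing with
(\ref{est}), we find
$$\|B\eta\|^2\geq(1-\tfrac s4)\|\eta\|^2.$$
Finally we take squared norms in (\ref{fp}) and use (\ref{Eeta}):
$$\|\eta\|^2\geq(1-s)^2\|B\eta\|^2+2s(1-s)\|E\eta\|
\geq(1-\tfrac{9s}4)\|\eta\|^2+\tfrac{9s}8\|\eta\|.$$
Since $\eta\neq0$, this gives $\|\eta\|\geq\frac12$. Therefore
$\lgl\xi_0,\eta\rgl\geq(1-s)\|E\eta\|\geq\frac9{32}>\frac14$.
\qed

\begin{thm}\label{drift}
Under {\bf A1} there is a strongly continuous contraction semigroup $C_t$ on $h$
with $C_t\prec T_t$ for all $t\geq0$.
\end{thm}
\prf
Let $B_n,\eta_n$ be given by Lemma \ref{fixed} for $t=t_n$. Pass to a subsequence
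as in Lemma \ref{limit} along which $\eta_n$ has a weak limit $\eta$. Then
$\lgl\xi_0,\eta\rgl\geq\frac14$, so $\eta\neq0$. For dyadic $r$, telescoping gives
$\|B_n^{r/t_n}\eta_n-\eta_n\|\leq2\kappa r$. The adjoints of $B_n^{r/t_n}$ converge
strongly, so that $B_n^{r/t_n}\eta_n\raro C_r\eta$ weakly. Hence
$\|C_r\eta-\eta\|\leq2\kappa r$, and Lemma \ref{limit} applies.
\qed

\section{Lindblad type form of the generator}
For an admissible pair, let $\cll_{\max}$ be the operator in $\cla$ defined on
those compact $y$ for which the form $\clf(y)$ is given by a compact operator, that
operator being $\cll_{\max}(y)$. We can now prove the main result. Once the drift
is known, extracting $R$ from the remainder follows a familiar pattern (cf.
\cite{Dav2}, \cite{GS}, \cite{SHW}).

\begin{thm}\label{main}
Every strongly continuous semigroup $T_t$ of CP contractions on $\cla$ is the
restriction of a standard q.d.s. More precisely, strongly continuous semigroups
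$C_t=e^{tK}\prec T_t$ exist, and for each of them there is an $R$ such that :\\
(i) $(K,R)$ is admissible;\\
(ii) $T_t=T_t^{\min}$ for all $t$;\\
(iii) $\cll=\cll_{\max}$, with equality of domains.
\end{thm}
\prf
We extend $T_t$ to $\clb(h)$ by Lemma \ref{feller}. The existence of $C_t$ is
Theorem \ref{drift}. Consider the CP maps
$$\Phi_t(x)=t^{-1}(T_t(x)-C_t^*xC_t).$$
For $\xi\in\Dom(K)$,
\begin{equation}\label{bound}
\limsup_{t\raro0}\lgl\xi,\Phi_t(1)\xi\rgl
\leq\lim_{t\raro0}t^{-1}(\|\xi\|^2-\|C_t\xi\|^2)=-2\re\lgl\xi,K\xi\rgl.
\end{equation}
So for $\xi,\xi'\in\Dom(K)$ the functionals $x\mapsto\lgl\xi',\Phi_t(x)\xi\rgl$
stay bounded in norm as $t\raro0$. On the dense subspace $\Dom(\cll)$ they converge
to
\begin{equation}\label{rem}
\lgl\xi',\cll(x)\xi\rgl-\lgl K\xi',x\xi\rgl-\lgl\xi',xK\xi\rgl.
\end{equation}
Hence they converge for every $x\in\cla$, to a limit $\Phi(x)[\xi',\xi]$ which is
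norm-continuous in $x$.

Let $\bar h$ be the conjugate Hilbert space. By complete positivity, the formula
\begin{equation}\label{kernel}
\lgl\bar\zeta'\ot\xi',\bar\zeta\ot\xi\rgl=\Phi(\zeta'\zeta^*)[\xi',\xi]
\end{equation}
defines a positive semidefinite form on $\bar h\ot_{\rm alg}\Dom(K)$. Let $k_0$ be
the associated Hilbert space, and $[\zeta,\xi]$ the class of $\bar\zeta\ot\xi$. By
(\ref{bound}), $[\zeta,\xi]$ is continuous for the norm in $\zeta$ and the graph
norm in $\xi$, so that $k_0$ is separable. For an orthonormal basis $(e_m)$ of $h$
we set
$$R\xi=\sum_me_m\ot[e_m,\xi].$$
Since $\sum_{m\leq N}e_me_m^*\leq1$, (\ref{bound}) shows that the series converges
and that (\ref{adm}) holds. This proves (i). We have
$(\zeta^*\ot1)R\xi=[\zeta,\xi]$, and therefore
\begin{equation}\label{PhiR}
\Phi(x)[\xi',\xi]=\lgl R\xi',(x\ot1)R\xi\rgl
\end{equation}
for $x$ of rank one, hence for all $x\in\cla$. Together with (\ref{rem}) this says
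that $\cll\subseteq\cll_{\max}$.

For $x\in\cla$, the compact operator $y=G_\lambda(x)$ thus satisfies
$\lambda y-\clf(y)=x$. By Lemma \ref{unique}, $G_\lambda(x)=G_\lambda^{\min}(x)$.
Uniqueness of Laplace transforms and normality now give (ii). The same lemma shows
that $\lambda-\cll_{\max}$ is injective. As it extends the surjective operator
$\lambda-\cll$, (iii) follows.
\qed

The pairs which occur are described as follows.

\begin{crlre}
The minimal semigroup of an admissible pair satisfies {\bf A1} if and only if
$\lambda-\cll_{\max}$ has dense range in $\cla$ for every $\lambda>0$.
\end{crlre}
\prf
By (\ref{master}), $y=G^{\min}_\lambda(x)$ solves $\lambda y-\clf(y)=x$. Under
{\bf A1} it is compact whenever $x$ is, so the range is all of $\cla$. Conversely,
if the ranges are dense then $G^{\min}_\lambda(\cla)\subseteq\cla$ by Lemma
\ref{unique}. For $x\in\cla$ we have $\lambda G_\lambda^{\min}(x)\raro x$ weakly in
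$\cla$ as $\lambda\raro\infty$, so the elements $y=G^{\min}_\lambda(x)$ span a
norm-dense subspace. For such $y$ the orbit $t\mapsto T^{\min}_t(y)$ is
norm-continuous. Hence $T_t^{\min}(y)$ is the norm limit of the compact operators
$(\frac ntG^{\min}_{n/t})^n(y)$.
\qed

When the trace is not increased, the range condition can be replaced by an
inequality. By the Schwarz inequality $T_t$ is then a contraction of $L^2(\tau)$,
and we shall identify its adjoint. The second pair appearing below is the
time-reversed one, which enters as a hypothesis in \cite{MoS} and is used through
that reference in \cite{GS}.

\begin{thm}\label{trace}
A q.d.s. satisfies {\bf A2} if and only if it is the minimal semigroup of an
admissible pair $(K,R)$ such that $\Dom(K^*)\subseteq\Dom(R_i^*)$ for all $i$ and
\begin{equation}\label{dual}
\sum_i\|R_i^*\zeta\|^2\leq-2\re\lgl\zeta,K^*\zeta\rgl,\qquad\zeta\in\Dom(K^*).
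\end{equation}
In that case every $R_i$ is closable, and the adjoint of $T_t$ in $L^2(\tau)$ is
given by the minimal semigroup $T'_t$ of the pair $(K^*,(R_i^*))$.
\end{thm}
\prf
Assume {\bf A2}. By Lemma \ref{feller}, Theorem \ref{main} applies, and we keep the
notation of its proof. For $\zeta\in\Dom(K^*)$ the operator
$\Phi_t(\zeta\zeta^*)$ is positive, and
$$\tau(\Phi_t(\zeta\zeta^*))\leq t^{-1}(\|\zeta\|^2-\|C_t^*\zeta\|^2).$$
So for orthonormal vectors $\xi_1,\ldots,\xi_N\in\Dom(K)$, (\ref{PhiR}) gives
$$\sum_{m=1}^N\sum_i|\lgl\zeta,R_i\xi_m\rgl|^2
=\lim_{t\raro0}\sum_{m=1}^N\lgl\xi_m,\Phi_t(\zeta\zeta^*)\xi_m\rgl
\leq-2\re\lgl\zeta,K^*\zeta\rgl.$$
The case $N=1$ shows that $\zeta\in\Dom(R_i^*)$. An orthonormal basis of $h$ taken
from $\Dom(K)$ then gives (\ref{dual}).

Conversely, suppose that (\ref{dual}) holds. Then the $R_i^*$ are densely defined
and $(K^*,(R_i^*))$ is admissible. Let $P',Q'$ be the corresponding maps, and $Q'_*$
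the predual of $Q'$. Take $x=\zeta\zeta^*$ and $y=\xi\xi^*$, with
$\zeta\in\Dom(K^*)$ and $\xi\in\Dom(K)$. Both $\tau(y\,QP(x))$ and
$\tau(x\,Q'P'(y))$ are equal to
$$\int_0^\infty\!\!\int_0^\infty e^{-\lambda(s+t)}
\sum_i|\lgl C_s^*\zeta,R_iC_t\xi\rgl|^2\,ds\,dt.$$
By linearity and continuity they agree for all $x,y$ of trace class. Since
$\tau(yP(z))=\tau(zP'(y))$ for $z$ of trace class, this means that $QP=PQ'_*$ on the
trace class. By iteration, $\tau(y\,Q^nP(x))=\tau(x\,(Q')^nP'(y))$ for all $n$. We
sum over $n$ and invert the Laplace transform to obtain
$$\tau(y\,T^{\min}_t(x))=\tau(x\,T'_t(y)).$$
For $x\geq0$, letting $y$ increase to $1$ gives
$\tau(T_t^{\min}(x))=\tau(xT_t'(1))\leq\tau(x)$. The same identity proves the
statement about adjoints.
\qed

For symmetric semigroups on $\clb(h)$ we obtain a generator of the kind used in
\cite{GS}, with no group action and no assumption on domains.

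\begin{crlre}
A q.d.s. is $\tau$-symmetric if and only if it is the minimal semigroup of an
admissible pair in which $K$ is self-adjoint and every $R_i$ is symmetric. If it is
also conservative, then $K=-\frac12R^*R$ as forms on $\Dom(K)$.
\end{crlre}
\prf
For such a pair (\ref{dual}) is just (\ref{adm}), and $T'_t=T_t$. This proves
sufficiency. Conversely, let $T_t$ be symmetric, and let $D_t\prec T_t$ be a
semigroup given by Theorem \ref{drift}. By symmetry $D_t^*\prec T_t$ as well. So the
positive operators $B_n=D^*_{t_n/2}D_{t_n/2}$ satisfy $B_n\prec T_{t_n}$. For a unit
vector $\eta$ in the domain of the generator of $D_t$ there is $c$ with
$\lgl\eta,B_n\eta\rgl\geq1-ct_n$. By Jensen's inequality
$\lgl\eta,B_n^{r/t_n}\eta\rgl\geq(1-ct_n)^{r/t_n}$ for large $n$. The limits $C_r$ of
Lemma \ref{limit} are thus self-adjoint contractions with
$\lgl\eta,C_r\eta\rgl\geq e^{-cr}$, so that $C_r\eta\raro\eta$. Hence we may take
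$K=K^*$ in Theorem \ref{main}.

The maps $\Phi_t$ are now $\tau$-symmetric, and (\ref{kernel}) gives
$$\lgl[\zeta',\xi'],[\zeta,\xi]\rgl=\lgl[\xi,\zeta],[\xi',\zeta']\rgl,
\qquad\xi,\xi',\zeta,\zeta'\in\Dom(K).$$
So $[\zeta,\xi]\mapsto[\xi,\zeta]$ extends to a conjugation of $k_0$. If the basis
$(f_i)$ is chosen among its fixed vectors, then
$\lgl\zeta,R_i\xi\rgl=\lgl f_i,[\zeta,\xi]\rgl=\lgl R_i\zeta,\xi\rgl$. The last
assertion is (\ref{master}) with $x=1$.
\qed

\section{Applications and examples}
We first treat a class of semigroups for which {\bf A1} comes from a quantum group
action. We then show that the trace cannot be replaced by a state.

\subsection{L\'evy processes on quantum groups}
Let $\GG$ be a locally compact quantum group such that $h=L^2(\GG)$ is separable. Let
$\clq=C_0^u(\GG)$ be its universal $C^*$ algebra, with coproduct $\Delta$, counit
$\epsilon$ and convolution $\mu*\nu=(\mu\ot\nu)\Delta$. We need the following facts
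from \cite{Kus}. The predual $L^1(\GG)$ of $L^\infty(\GG)$ is an ideal of $\clq^*$.
There is a unitary multiplier $U$ of $\cla\ot\clq$ with
$$(\id\ot\Delta)(U)=U_{13}U_{12},\qquad(\id\ot\epsilon)(U)=1,$$
whose coefficients $U_{\zeta,\xi}=(\zeta^*\ot1)U(\xi\ot1)$ span a dense subspace of
$\clq$. Its image in $\clb(h\ot h)$ is $\hat W=\Sigma W^*\Sigma$, where $W$ is the left
multiplicative unitary and $\Sigma$ the flip. The quantum group is {\bf regular}
(\cite{BS}) if the operators
$$c_{\zeta,\eta}=(\zeta^*\ot1)\hat W(1\ot\eta),\qquad\zeta,\eta\in h,$$
span a dense subspace of $\cla$. Locally compact groups, their duals, and all compact
or discrete quantum groups are regular.

Let $\Gamma_t(k)$ be the symmetric Fock space over $L^2([0,t];k)$, with vacuum $\Omega$.
The time shift identifies $\Gamma_{s+t}(k)$ with $\Gamma_s(k)\ot\Gamma_t(k)$.

\begin{thm}\label{levy}
Let $\GG$ be regular, and let $(\mu_t)_{t\geq0}$ be states of $\clq$ such that
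$\mu_{s+t}=\mu_s*\mu_t$ and $\mu_t\raro\mu_0=\epsilon$ pointwise as $t\raro0$. Then there
are a Hilbert space $k_1$ and nondegenerate $\ast$-representations $j_t$ of $\clq$ on
$\Gamma_t(k_1)$ such that :\\
(i) $j_{s+t}=(j_s\ot j_t)\Delta$;\\
(ii) $\lgl\Omega,j_t(q)\Omega\rgl=\mu_t(q)$ for $q\in\clq$;\\
(iii) the vectors $j_{t_1}(q_1)\Omega\ot\cdots\ot j_{t_n}(q_n)\Omega$ with
$t_1+\cdots+t_n=t$ are total in $\Gamma_t(k_1)$;\\
(iv) $t\mapsto j_t(q)\ot1$ is strongly continuous on the Fock space over
$L^2({\mathbb R}_+;k_1)$.
\end{thm}
\prf
As in \cite{GS}, we pass to a semigroup on $\clb(h)$ and dilate it there. For
$\mu\in\clq^*$ put $T_\mu(x)=(\id\ot\mu)(U^*(x\ot1)U)$, so that
$T_\mu T_\nu=T_{\mu*\nu}$. If $\omega\in L^1(\GG)$ is the vector functional
$\lgl\eta',\cdot\,\eta\rgl$, then
$$T_\omega(\zeta'\zeta^*)=c_{\zeta',\eta'}^*c_{\zeta,\eta}.$$
By regularity the averages $T_\omega(x)$, with $\omega\in L^1(\GG)$ and $x\in\cla$, are
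therefore compact and span a dense subspace of $\cla$. Since $L^1(\GG)$ is an ideal, every
$T_\mu$ preserves this subspace, and hence preserves $\cla$.

Put $T_t=T_{\mu_t}$ and $C_t=(\id\ot\mu_t)(U)$. The contraction semigroup $C_t$ is weakly
continuous at $0$, hence strongly continuous. Let $(\clh_t,\pi_t,\Omega_t)$ be the GNS
triple of $\mu_t$, and let $V'_t\xi=(\id\ot\pi_t)(U)(\xi\ot\Omega_t)$. Then
$$T_t(x)=(V_t')^*(x\ot1)V'_t,\qquad C_t=(1\ot\Omega_t^*)V'_t\prec T_t.$$
The CP map $x\mapsto T_t(x)-C_t^*xC_t$ sends $1$ to $1-C_t^*C_t$, which tends strongly to
$0$. So $T_t(x)\raro x$ ultraweakly as $t\raro0$, and $T_t$ is a q.d.s. satisfying
{\bf A1}. By Theorem \ref{main} it is the minimal semigroup of a pair $(K,R)$ with
$e^{tK}=C_t$.

We now use the usual Fock space form of the minimal semigroup (see \cite{SHW}). By
(\ref{adm}), $(J\xi)(r)=RC_r\xi$ extends to a contraction
$J:h\raro L^2({\mathbb R}_+;h\ot k_0)$. We regard $n$-particle vectors as functions of $n$
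ordered times. Define $V_t^{(0)}\xi=C_t\xi\ot\Omega$. Recursively, let the value of
$V_t^{(n+1)}\xi$, when the first time is $r$, be $(V^{(n)}_{t-r}\ot1)(J\xi)(r)$, the
remaining $n$ times being counted from $r$. Then
$(V_t^{(n)})^*(x\ot1)V_t^{(n)}=T_t^{(n)}(x)$ by induction. Hence
$V_t=\sum_nV_t^{(n)}$ maps $h$ into $h\ot\Gamma_t(k_0)$, and $T_t(x)=V_t^*(x\ot1)V_t$. We
have $(J\xi)(s+r)=(JC_s\xi)(r)$. Separating the times before and after $s$, we get
\begin{equation}\label{flow}
V_{s+t}=(V_t)_{13}V_s:h\raro h\ot\Gamma_s(k_0)\ot\Gamma_t(k_0).
\end{equation}

The vectors $(\zeta^*\ot1)V'_t\xi=\pi_t(U_{\zeta,\xi})\Omega_t$ are total in $\clh_t$.
Since $V_t$ and $V_t'$ dilate the same map, there is an isometry
$\iota_t:\clh_t\raro\Gamma_t(k_0)$ with $(1\ot\iota_t)V'_t=V_t$. Both
$(1\ot\Omega^*)V_t$ and $(1\ot\Omega_t^*)V'_t$ equal $C_t$, so that
$\iota_t^*\Omega=\Omega_t$. These are unit vectors, and hence $\iota_t\Omega_t=\Omega$.

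Next we form the inductive limit over partitions, as in \cite{Sch} and \cite{BhS}. The
map
$$\pi_{s+t}(q)\Omega_{s+t}\mapsto(\pi_s\ot\pi_t)(\Delta(q))(\Omega_s\ot\Omega_t)$$
is an isometry of $\clh_{s+t}$ into $\clh_s\ot\clh_t$ which intertwines the representations
of $\clq$. Its composition with $\iota_s\ot\iota_t$ is $\iota_{s+t}$, as (\ref{flow}) shows
for $q=U_{\zeta,\xi}$. Thus the subspaces
$\iota_{t_1}\clh_{t_1}\ot\cdots\ot\iota_{t_n}\clh_{t_n}$ of $\Gamma_t(k_0)$ increase when the
partition $t=t_1+\cdots+t_n$ is refined, and the representations given on them by the
iterated coproduct are compatible. Let $F_t$ be the closure of their union, and $j_t$ the
resulting representation on $F_t$. Then $\Omega\in F_t$ and $F_{s+t}=F_s\ot F_t$, and
(i)--(iii) hold with $F_t$ in place of $\Gamma_t(k_1)$.

Let $\Pi_t$ be the projection onto $F_t$, so that $\Pi_{s+t}=\Pi_s\ot\Pi_t$ and
$\Pi_t\Omega=\Omega$. The one-particle space is the intersection, over $0<s<t$, of the
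subspaces
$$(\Omega^\perp\ot\Omega)\oplus(\Omega\ot\Omega^\perp)
\subseteq\Gamma_s(k_0)\ot\Gamma_{t-s}(k_0),$$
and so it is preserved by $\Pi_t$. On it $\Pi_t$ commutes with multiplication by each
$1_{[0,s]}$. It is therefore given by a measurable field of projections $p_1(r)$ on $k_0$,
which does not depend on $t$. The product rule gives $p_1(r+s)=p_1(r)$ almost everywhere for
each $s$, so the field is a constant $p_1$. The vacuum and the products of one-particle
vectors supported in disjoint intervals are total. Hence $\Pi_t$ is the second quantization
of $1\ot p_1$, that is, $F_t=\Gamma_t(k_1)$ with $k_1=p_1k_0$.

For (iv), let $U_{[s,t]}$ be the unitary $(\id\ot j_{t-s})(U)$, acting on $h$ and on the Fock
space of $[s,t]$. By (i), $U_{[0,t]}=U_{[s,t]}U_{[0,s]}$. If the unit vector $\psi$ is in the
vacuum on $[s,t]$, then
$$\|(U_{[s,t]}-1)(\xi\ot\psi)\|^2=2\re\lgl\xi,(1-C_{t-s})\xi\rgl.$$
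The vectors which are in the vacuum near a given time are dense. So $t\mapsto U_{[0,t]}$ is
strongly continuous, and (iv) follows by taking coefficients.
\qed

\begin{rmrk}
{\rm Regularity was used only to obtain {\bf A1}. We do not know whether Theorem
\ref{levy} holds for every non-regular quantum group.}
\end{rmrk}

\subsection{Symmetry with respect to a state}
The following is a quantum version of Blackwell's chain with only instantaneous states
\cite{Bl}.

\begin{ppsn}
There are a faithful normal state $\varphi$ on $\clb(h)$ and a conservative q.d.s. with
$\varphi(T_t(x)y)=\varphi(xT_t(y))$ for all $x,y$, such that no strongly continuous
semigroup $C_t$ satisfies $C_t\prec T_t$. In particular this q.d.s. is not standard.
\end{ppsn}
\prf
Let $h$ be the infinite tensor product of copies of ${\mathbb C}^2$, indexed by $n\geq1$, along
the first basis vector. Let $\rho_n={\rm diag}(1-2^{-n},2^{-n})$. For each set $S$ of indices,
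$\rho_S=\bigotimes_{n\in S}\rho_n$ is a faithful density operator of norm
$\prod_{n\in S}(1-2^{-n})$. Let $\varphi$ be the state with density $\rho_{\mathbb N}$. On the
trace class let $\Psi_S$ be the channel which traces out the factors in $S$ and replaces them by
$\rho_S$. Then $\Psi_S\Psi_{S'}=\Psi_{S\cup S'}$, and the adjoint of $\Psi_S$ is a
$\varphi$-preserving conditional expectation. If $\sigma=\sigma_0\ot\rho_{\{n>N\}}$, then
$\Psi_S(\sigma)$ depends only on $S\cap\{1,\ldots,N\}$. Such operators are dense, so
$S\mapsto\Psi_S(\sigma)$ is continuous in trace norm for every $\sigma$, the subsets being given
the product topology.

Let $S_t$ be the random set which contains the indices $n$ independently, with probabilities
$1-e^{-2^nt}$, and let $T_{t*}$ be the expectation of $\Psi_{S_t}$. By the above remarks this is
the predual of a conservative q.d.s. with the stated symmetry. For any unit vector $\xi$ we have
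$\|\Psi_S(\xi\xi^*)\|\leq\|\rho_S\|$, and therefore
$$\|T_{t*}(\xi\xi^*)\|\leq\prod_n\left(1-2^{-n}(1-e^{-2^nt})\right)\leq e^{-g(t)},\qquad
g(t)=\sum_n2^{-n}(1-e^{-2^nt}).$$
Here $g(t)/t\raro\infty$ as $t\raro0$. If $e^{tK}\prec T_t$ and $\xi\in\Dom(K)$, the left side
is at least $\|e^{tK}\xi\|^2=1-O(t)$, which is a contradiction.
\qed

\end{document}
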